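# Edge statistics in large non-periodic band matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the law of the largest eigenvalues of an $N\times N$ random band matrix of bandwidth $W$ without periodic boundary conditions. For $N^{5/6}\ll W\ll N$, they converge to the Airy process, and the largest one obeys the Tracy–Widom law. The boundary moves the spectral edge from $2$ to $2-(\kappa+o(1))(W/N)^4$, with $\kappa\simeq77.9$, and widens the fluctuations by a constant factor. Both constants come from a Weierstrass elliptic function. For $W\sim\alpha N^{5/6}$, we obtain a different limiting process. The proofs express large moments as sums over labeled maps confined between two walls.

## 1. Introduction

Random band matrices interpolate between Wigner matrices and random Schrödinger operators, and serve in physics as models of disordered wires [1,2]. A basic question is how wide the band must be for the eigenvalues to behave as in the Gaussian ensembles GOE ($\beta=1$) and GUE ($\beta=2$). In these ensembles, with entries of variance $1/N$ and eigenvalues $\mu_1\ge\mu_2\ge\cdots$, the points $N^{2/3}(\mu_i-2)$ converge to the Airy$_\beta$ process, whose top point has the Tracy–Widom law [3,4].

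At the spectral edge, the question was answered by Sodin [5] for *periodic* band matrices with random signs or phases: the Airy process appears precisely when $W\gg N^{5/6}$. Liu and Zou then treated the critical bandwidth and higher-dimensional tori [6], as well as sub-Gaussian entries and general doubly stochastic variance profiles [7].

These works require the variances in every row to sum to $1$, which allows an expansion in Chebyshev polynomials. Relaxing this constraint is noted in [7] to need further ideas. The constraint fails for the ordinary band matrix, whose entries vanish for $|x-y|>W$. For this matrix there are leading-order results on the norm, see [8], but to our knowledge the fluctuations were unknown for every $W=o(N)$. Unequal row sums are allowed in the theory of Wigner-type matrices [9], but the edge universality theorem of [10] needs all variances to be of order $1/N$.

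Our aim is to solve the non-periodic problem down to and including the critical bandwidth. We consider the Hermitian matrix
$$H_{xy}=\sqrt{s_{xy}}\;\xi_{xy},\qquad s_{xy}=\frac{\mathbf 1_{|x-y|\le W}}{2W+1},\qquad x,y\in I=\{1,\dots,N\}.\tag{1.1}$$
The $\xi_{xy}$, $x\le y$, are independent, have symmetric laws, and satisfy $\mathbb E|\xi_{xy}|^{2p}\le\theta^pp!$ for a fixed $\theta\ge4$. For $x\ne y$ we assume $\mathbb E|\xi_{xy}|^2=1$, and either that $\xi_{xy}$ is real ($\beta=1$) or that $\mathbb E\xi_{xy}^2=0$ ($\beta=2$). Throughout, $W\ge cN^{5/6}$ and $L=N/W\to\infty$.

We show that, for $W\gg N^{5/6}$, *the points $N^{2/3}(\mu_i-E)/\gamma$ converge to the Airy$_\beta$ process*. Here $E=2-(\kappa+o(1))L^{-4}$ is deterministic, and $\kappa$ and $\gamma>1$ are explicit constants. Thus the boundary, which affects a vanishing fraction of the rows, shifts $\mu_1$ by much more than its fluctuations and also changes their size. For $W\sim\alpha N^{5/6}$, we show that *a limiting process still exists, but is not an affine image of the Airy process*.

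We use several known techniques. The reduction of large moments to trivalent diagrams is due to Okounkov [11] and Feldheim and Sodin [12]. Labeled maps were reduced to finitely many backbones by Chapuy, Marcus and Schaeffer [13]. The propagator carried by a backbone edge in the presence of a wall, and its Schrödinger equation, appear in Guitter's work on toroidal maps [14]. For $W=1$, trees between two walls were counted by Bouttier, Di Francesco and Guitter [15], who found a Weierstrass scaling form. The matrix $F$ below and its Perron vector are standard in the study of vector Dyson equations [9]. What is new is their control at the singular point, uniformly as $L\to\infty$.

Section 2 contains these estimates and locates the edge. Section 3 expands the moments of $H$ over backbones and derives a convergence criterion. We apply it to wide bands in Section 4 and to the critical bandwidth in Section 5. Section 6 lists some remaining questions.

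## 2. Basic tools: labeled trees between two walls

Vectors are multiplied entrywise and also act as diagonal matrices. We write $\|\cdot\|$ for the Euclidean or operator norm, and $N$ is always large. Let $S=(s_{xy})$, and let $P$ be the random walk kernel given by the same formula on all of $\mathbb Z$. We use the standard bound $P^j_{xy}\le C/(W\sqrt j)$ for $j\ge1$, and set $J=\lceil L^2\rceil$.

A *labeling* of a graph assigns a label $\ell\in I$ to each vertex. Its weight is the product over the edges of $s_{xy}$, where $x,y$ are the labels of the two endpoints. Let $m_x(z)$ be the generating function of labeled planted plane trees with root label $x$, with a factor $z^{-2n-1}$ for $n$ edges. It is the increasing limit of the iterates of $m\mapsto z^{-1}(1+m\,Sm)$ started from $0$. When finite, it satisfies
$$1/m=z-Sm .\tag{2.1}$$
The iteration shows that $m\ge1/z$, that any positive solution of (2.1) dominates $m$, and that $m\le m_{\rm sc}(z)=(z-\sqrt{z^2-4})/2$ for $z\ge2$. It also shows that $m$ is *bell-shaped*, that is, symmetric about the middle of $I$ and non-decreasing towards it. Indeed, products and $S$ preserve this property of non-negative vectors.

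We define the *edge* by
$$E=\inf\{z>0:\ m(z)<\infty\}\in(0,2].$$
Since $Sm<z$, the vector $m^*=m(E)$ is finite, solves (2.1), and satisfies $\sum_xm^*_x\le4N$.

Let $F_z$ be the symmetric matrix with entries $m_x(z)s_{xy}m_y(z)$, and let $F=F_E$. For $z>E$, differentiating (2.1) gives $(1-F_z)(-\partial_z\log m)=m$, so $\|F_z\|<1$ by the Perron–Frobenius theorem. If $\|F\|<1$, the implicit function theorem would give a positive solution of (2.1) below $E$. Hence $\|F\|=1$. Let $f$ be the positive unit vector with $Ff=f$. It is bell-shaped, by power iteration.

Set $v=1-m^*$ on $I$ and $v=1$ outside. Equation (2.1) becomes
$$(P-1)v=\frac{v^2}{m^*}+2-E\qquad\text{on }I.\tag{2.2}$$

**Lemma 1.** *We have $2-E\le CL^{-4}$, and $v_x\le C_\delta L^{-2}$ for $\delta N\le x\le(1-\delta)N$. For all $x\in I$,*
$$v_x\ge\frac{W^2}{4(x+2W)^2}-CL^{-2}.\tag{2.3}$$

*Proof.* Let $\psi_x=\chi(x/N)^4$ with $\chi\in C_c^\infty(0,1)$. Taylor's formula gives $|(P-1)\psi|\le CL^{-2}(\sqrt\psi+L^{-2})$. Testing (2.2) against $\psi$, we get
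$$\sum\psi\Big(\frac{v^2}{m^*}+2-E\Big)=\sum v\,(P-1)\psi\le\frac12\sum\psi\frac{v^2}{m^*}+CL^{-4}\sum_I(m^*+|v|).$$
Hence $2-E\le CL^{-4}$ and $\sum\psi v^2/m^*\le CNL^{-4}$.

The quantity $v^2/m^*=m^*+1/m^*-2$ grows as $m^*$ moves away from $1$. If $x\in[\delta N,(1-\delta)N]$, then $v\ge v_x$ on $[\delta N/2,\delta N]$, and the upper bound on $v_x$ follows. Similarly, if $x$ lies outside the middle half $I'$ of $I$, then $v\le v_x$ on $I'$, whence $v_x\ge-CL^{-2}$.

For $x\in I'$, run the walk from $x$ and let $Y$ be its first position outside $I'$. By (2.2),
$$(Pv)_x=\mathbb E\,v_Y-\sum_{y\in I'}g_{xy}\Big(\frac{v_y^2}{m^*_y}+2-E\Big),$$
where $g_{xy}$ is the mean number of visits to $y$ at positive times before the exit. The first $J$ steps contribute at most $CL/W$ to $g_{xy}$, and the walk exits during any $J$ steps with probability at least $c$. So $g_{xy}\le CL/W$ and $(Pv)_x\ge-CL^{-2}$. As $1/m^*=E-1+Pv$, we conclude that $v\ge-C_0L^{-2}$ everywhere. We enlarge $C_0$ so that also $2-E\le C_0^2L^{-4}$.

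Finally, consider the barrier $b_a(x)=W^2/(4(x+a)^2)-2C_0L^{-2}$ on $[1-W,N+W]$, for $a\ge2W$. It is at most $1/4$, and lies strictly below $v$ for large $a$. Suppose that, as $a$ decreases, it first touches $v$ at a point $x$, necessarily in $I$. Put $y=W^2/(4(x+a)^2)$. From $v_x\ge-C_0L^{-2}$ we get $y\ge C_0L^{-2}$, hence $|v_x|\le y$. The right side of (2.2) is then at most $3y^2$. The left side is at least $(P-1)b_a(x)\ge W^2b_a''(x)/6=4y^2$. This contradiction proves (2.3). ∎

In particular $m^*\le1+CL^{-2}$, so that
$$F^j_{xy}\le CP^j_{xy}\le\frac{C}{W\sqrt j}\quad(1\le j\le2J),\qquad F^J_{xy}\le\frac CN .\tag{2.4}$$
Every unit eigenvector of $F$ with eigenvalue at least $1-L^{-2}$ therefore has entries $O(N^{-1/2})$.

We now pass to the rescaled position $X=x/N$. The relevant equations on $(0,1)$ are
$$u''=u^2+\Lambda,\qquad u(0^+)=u(1^-)=+\infty,\tag{2.5}$$
$$\varphi''=2u\varphi .\tag{2.6}$$
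A solution of (2.5) is six times a Weierstrass function, so $u=6X^{-2}+O(X^2)$ at $0$, and likewise at $1$. The exponents of (2.6) at the endpoints are $-3$ and $4$. Its bounded solutions thus vanish there to order four, and form a space of dimension at most one.

**Lemma 2.** *There is a largest $\Lambda$ for which (2.5) is solvable. For this value the solution $u$ is unique, and (2.6) has a bounded positive solution $\varphi$ with $\int\varphi^2=1$. Locally uniformly in $X\in(0,1)$,*
$$36L^4(2-E)\to\Lambda,\qquad6L^2v_x\to u(X),\qquad\sqrt Nf_x\to\varphi(X).$$
*All eigenvalues of $F$ but the top one are at most $1-cL^{-2}$.*

*Proof.* By Lemma 1, (2.4) and Helly's selection theorem, the three quantities have subsequential limits $\Lambda,u,\varphi$. On smooth test functions, $6L^2(P-1)$ converges to $\partial_X^2$. We pass to the limit in (2.2) and in
$$(P-1)(m^*f)=\big((m^*)^{-2}-1\big)m^*f ,$$
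and obtain the two differential equations. The limits are therefore smooth, and monotonicity makes the convergence locally uniform. The boundary condition in (2.5) follows from (2.3). By bounded convergence $\int\varphi^2=1$, so $\varphi>0$.

Let $\tilde u$ solve (2.5) with a constant $\tilde\Lambda$. Then $d=\tilde u-u$ satisfies $d''-2ud=d^2+\tilde\Lambda-\Lambda$. Integrating against $\varphi$ produces no boundary terms, and gives
$$(\Lambda-\tilde\Lambda)\int\varphi=\int\varphi\,d^2 .$$
Hence $\Lambda$ is maximal and $u$ is unique, so the limits do not depend on the subsequence.

Suppose that the last claim fails. Along a subsequence there are then unit eigenvectors $f'\perp f$ with eigenvalue $1-o(L^{-2})$. The vector $g=m^*f'$, extended by zero, satisfies $\langle g,(1-P)g\rangle\le CL^{-2}$. The Fourier symbol of $1-P$ is at least $c\min(W^2\omega^2,1)$ on $[-\pi,\pi]$, so
$$\|g_{\cdot+n}-g\|^2\le C(L^{-2}+n^2/N^2).$$
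The step functions $\sqrt Ng_{\lceil NX\rceil}$ are thus precompact in $L^2(0,1)$, and they are uniformly bounded. A limit point is a bounded solution of (2.6), of norm $1$ and orthogonal to $\varphi$. This is impossible. ∎

Let us compute $\Lambda$. The solution of $U''=U^2+1$ with minimum value $p$ lives on an interval of length
$$\mathcal L(p)=\sqrt6\int_0^\infty\frac{dy}{\sqrt{y(y^2+3py+3p^2+3)}} .$$
Rescaled to $(0,1)$, it solves (2.5) with the constant $\mathcal L(p)^4$, and every solution with a positive constant arises in this way. Put $\sigma=-p/\sqrt{1+p^2}$ and $\mathbf K(x)=\int_0^{\pi/2}(1-x\sin^2t)^{-1/2}dt$. Reducing the integral to Legendre form, we find
$$E=2-\frac{\kappa+o(1)}{L^4},\qquad\kappa=\frac\Lambda{36}=\frac{16}3\max_{|\sigma|<1}\,(1-\sigma^2)\,\mathbf K\Big(\frac12+\frac{\sqrt3}4\sigma\Big)^4\simeq77.9 .\tag{2.7}$$

Our last tool is the *propagator*, which counts chains with trees attached on both sides. For $z_a,z_b>E$, write $m^a=m(z_a)$, $m^b=m(z_b)$ and
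$$F^{ab}_{xy}=\sqrt{m^a_xm^b_x}\;s_{xy}\,\sqrt{m^a_ym^b_y},\qquad K^{ab}=\sum_{j\ge1}(F^{ab})^j .$$
Both decrease entrywise in $z_a$ and $z_b$. We write $K_z$ when $z_a=z_b=z$. Setting $z=E+\eta$ and $m(z)=m^*(1-h)$, we have $0\le h<1$, and (2.1) gives
$$\frac h{1-h}=Fh+\eta m^*,\qquad\text{hence}\qquad\sum_x\frac{f_xh_x^2}{1-h_x}=\eta\sum_xf_xm^*_x.\tag{2.8}$$

**Lemma 3.** *Fix $M$ and $\eta_0$. For $0<\eta\le ML^{-4}$, we have $h\le C\sqrt\eta$ and $\|F_z\|\le1-c\sqrt\eta$. For all $0<\eta\le\eta_0$,*
$$\sum_y(K_z)_{xy}\le\frac C{\sqrt\eta},\qquad(K_z)_{xy}\le\frac C{N\eta^{1/2}}+\frac C{W\eta^{1/4}} .\tag{2.9}$$

*Proof.* Let $\eta\le ML^{-4}$. Iterating $h\le Fh+\eta m^*$ and using (2.4), we get
$$\max h\le\frac CN\sum h+CJ\eta,\qquad J\eta\le C\sqrt\eta .$$
On $[\delta N,(1-\delta)N]$ we have $f\ge c_\delta N^{-1/2}$. So (2.8) and the Cauchy–Schwarz inequality give $N^{-1}\sum h\le3\delta\max h+C_\delta\sqrt\eta$. Taking $\delta$ small yields $h\le C\sqrt\eta$.

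By (2.8), the vector $y=h/(1-h)$ satisfies $(1-F_z)y=hy+\eta m\ge\eta m$. This implies $\|F_z\|\le1-c\sqrt\eta$ and $K_zm\le y/\eta$, which is the bound on row sums. The bound on entries follows from $K_z=\sum_{j=1}^JF_z^j+K_zF_z^J$, since the first sum has entries $O(L^2/N)$.

We may take $M$ so large that $\eta\ge ML^{-4}$ implies $z\ge2+\eta/2$. In that range $m\le m_{\rm sc}(z)\le e^{-c\sqrt\eta}$. Then $K_z\le\sum_{j\ge1}e^{-cj\sqrt\eta}P^j$, which again gives (2.9). ∎

## 3. The backbone decomposition of large moments

In this section $\tau$ is any scale of order $N^{-2/3}$. Besides (2.9), we only use that $E\to2$, that $m$ and the row sums of $S$ are bounded, and that $s_{xy}\le1/W$ with $W\ge cN^{5/6}$. Everything therefore applies also to the GOE and GUE, with $s_{xy}=1/N$, $W=N$, $E=2$ and $m=m_{\rm sc}$.

Take $k$ oriented polygons with $n_1,\dots,n_k$ sides, each with a root corner. A *gluing* identifies their sides in pairs. Paired sides have opposite directions if $\beta=2$, and either relative direction if $\beta=1$. The result is a map $\mathfrak m$, possibly disconnected, with $k$ numbered faces and root vertices $\rho_1,\dots,\rho_k$. A polygon with no side is an isolated vertex. The *excess* $r$ is the number of edges minus the number of vertices, and $w(\mathfrak m)$ is the total weight of the labelings. For Gaussian entries with $\mathbb E\xi_{xx}^2=2/\beta$, Wick's formula reads
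$$\mathbb E\prod_a\operatorname{tr}H^{n_a}=\sum_{\mathfrak m}w(\mathfrak m).\tag{3.1}$$

Other entries are handled by markings. A *marking* consists of $j\ge0$ edges and a partition $\pi$ of their endpoints. We require that, once each class of $\pi$ is merged into one vertex, every marked edge be a loop or parallel to another marked edge. The marked gluing is *linked* if it is connected after this merging. Let $w_\pi(\mathfrak m)$ be the weight of the labelings that are constant on the classes. We claim that
$$\Big|\mathbb E\prod_a\operatorname{tr}H^{n_a}-\sum_{\mathfrak m}w(\mathfrak m)\Big|\le2\sum\theta^jw_\pi(\mathfrak m),\tag{3.2}$$
where the last sum runs over marked gluings of type $\beta=1$ with $j\ge1$.

To see this, expand the traces into families of closed paths. By symmetry, a family contributes only if it uses each pair $\{x,y\}$ an even number $2p_{xy}$ of times. Call a used pair bad if $x=y$ or $p_{xy}\ge2$. A family without bad pairs contributes exactly as in the Gaussian case. For any other family, the product of the $\xi$'s has expectation at most $\theta^j\prod p_{xy}!$ in modulus, in both models, where $j$ is the sum of $p_{xy}$ over bad pairs. This family comes from at least $\prod p_{xy}!$ labeled gluings. In each of them, mark the edges carrying bad pairs and group their endpoints by label. This gives (3.2).

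Call the roots and the endpoints of marked edges *special*. Starting from a gluing, delete non-special leaves until none is left, then erase the non-special vertices of degree two. The result is the *backbone* $\mathfrak b$. It is a gluing with the same excess, whose non-special vertices have degree at least three.

Conversely, we recover each gluing with backbone $\mathfrak b$ exactly once by subdividing the unmarked edges and then grafting a plane tree in every corner, with two trees in each root corner. A tree grafted at label $x$ in face $a$ contributes $m^a_x$. Sharing this factor between the two adjacent edges, we obtain
$$\mathcal A_{\mathfrak b}:=\sum_{\mathfrak m\to\mathfrak b}w_\pi(\mathfrak m)\prod_az_a^{-n_a-1}=\sum_\ell\prod_{a=1}^km^a_{\ell(\rho_a)}\prod_{e}K^{ab}_{\ell(e^-)\ell(e^+)} .\tag{3.3}$$
Here $\ell$ is constant on the classes of $\pi$. In the last product, $e^\pm$ are the endpoints of the edge $e$, the faces on its two sides are $a$ and $b$, and $K^{ab}$ is replaced by $F^{ab}$ if $e$ is marked.

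To a marked gluing we assign the *times* $t_a=n_a\tau/2$ and the *mass* $(\tau/2)^k\theta^jw_\pi(\mathfrak m)E^{-\sum n_a}$.

**Lemma 4.** *Fix $T$ and $k$, and consider the linked gluings with $\sum t_a\le T$.*

*(a) Those with $j=0$ and excess $r\ge0$ have total mass at most $C^{r+k}(r+1)^{-r/4}$, where $C$ does not depend on $r$ or $k$.*

*(b) Those with $j\ge1$ have total mass $O(1/(W\tau))$, which tends to zero.*

*Proof.* Let $i$ be the number of vertices lost in the merging. Let $p$ be the cycle rank of the graph $\mathcal H$ formed by the marked edges after the merging. By the definition of a marking, $j\le2p$ and $\mathcal H$ has at most $p$ components. We fix $r,j,i,p$, exclude the unmarked trees, and set
$$q=r+2k+2j,\qquad r'=r+i-p .$$
Since $r\ge-k$, we have $q\ge k+2j$. We also have $r'+2\le q\le r'+5p+2k$.

We first count the backbones. Summing $3-\deg$ over the vertices shows that they have at most $3q$ edges. Consider a component with excess $r_0$ and $k_0$ faces. It is coded by a rooted plane spanning tree with $2(r_0+1)$ dangling half-edges, a pairing of these with possible twists, and the positions and orientations of $k_0-1$ further root corners. The number of trees is exponential in the number of edges, and the other data have at most $(Cq)^{r_0+k_0}$ values. The marked edges have at most $2^{3q}$ choices, and $\pi$ has at most $4^j(2j)^i$. In total there are at most
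$$C^qq^{r+k+i}=C^qq^{r'+k+p}\tag{3.4}$$
marked backbones. The constant depends on $k$ only through the distribution of the faces among components, which plays no role in (a).

Next we bound (3.3) at $z_a=E+\eta$ with $\eta=q\tau$. The constraint $\sum t_a\le T$ forces $\eta\le3T+1$. By (2.9), the propagator has entries at most $C\tau q^{-1/4}$.

Merge the classes and contract each component of $\mathcal H$ to a point. We get a connected graph $\Gamma$ of excess $r'\ge-1$, with $V$ vertices, say. At most $k+p$ of them have degree below three, so
$$V-2r'=\sum(3-\deg)\le2(k+p).$$
This also holds when $\Gamma$ is a single point, because then $k+p\ge2$.

We sum the labels along a spanning tree made of a spanning forest of $\mathcal H$ and a spanning tree of $\Gamma$. The edges of this tree are bounded by row sums. The $p$ remaining marked edges and the $r'+1$ remaining propagators are bounded by their largest entries. This gives
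$$\mathcal A_{\mathfrak b}\le C^qN\,W^{-p}\,\eta^{-(V-1)/2}(\tau q^{-1/4})^{r'+1}\le C^q\tau^{-k}(W\tau)^{-p}q^{1/4-5r'/4-k-p}.$$

Replacing $z_a$ by $E$ in the weights costs at most a factor $C^ke^{2Tq}$. Multiplying by (3.4), we bound the mass by
$$C^q(W\tau)^{-p}q^{(1-r')/4}.$$
For $j=0$ we have $p=0$ and $r'=r$, which gives (a). For given $r'$ and $p$, the number of triples $(r,j,i)$ is polynomial in $r'+p$. The mass in (b) is thus at most
$$\sum_{r'\ge-1}\ \sum_{p\ge1}C^{r'+p+1}(r'+2)^{-r'/4}(W\tau)^{-p},$$
and $W\tau\ge cN^{1/6}$. ∎

From now on, backbones are connected and unmarked, and
$$z_a=Ee^{\lambda_a\tau/2}=E+(\lambda_a+o(1))\tau$$
with fixed $\lambda_a>0$. The propagators then have entries $O(N^{-2/3})$, so $\mathcal A_{\mathfrak b}=O(N^{\sum(1-\deg/3)})$. Call $\mathfrak b$ *generic* if its roots are $k$ distinct leaves and its other vertices are trivalent. It then has $2r+k$ trivalent vertices and $3r+2k$ edges. For any other backbone with at least one edge, $\tau^k\mathcal A_{\mathfrak b}\to0$.

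**Proposition 5.** *Suppose that, for all positive $\lambda_a$ and every generic backbone,*
$$\tau\sum_x\big(m^*_x-m_x(z_1)\big)\to\Phi(\lambda_1),\qquad\tau^k\mathcal A_{\mathfrak b}\to\mathcal A^\infty_{\mathfrak b}(\lambda_1,\dots,\lambda_k),$$
*where $\Phi(\lambda)=O(\sqrt\lambda)$ at infinity. Then the points $(\mu_i-E)/\tau$ converge in law, vaguely on $(-\infty,+\infty]$, to a point process $\{y_i\}$ on $\mathbb R$. Its law depends only on $\beta$, $\Phi$ and the $\mathcal A^\infty_{\mathfrak b}$.*

*More precisely, let $t\,\nu_0(dt)$ and $\nu_{\mathfrak b}$ be the measures with Laplace transforms $\Phi'$ and $\mathcal A_{\mathfrak b}^\infty$. The law is characterized by the joint cumulants of $Z_t=\sum_ie^{ty_i}$, $t>0$. The cumulant of order $k$ is the density of $\sum_{\mathfrak b}\nu_{\mathfrak b}$, summed over generic backbones with $k$ faces, with $\nu_0$ added when $k=1$.*

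*Proof.* For each backbone, place the mass of each of its gluings at the point $(t_a)$. By (3.3) and the continuity theorem for Laplace transforms, this measure converges vaguely to $\nu_{\mathfrak b}$, or to $0$ in the non-generic case. For trees, the first hypothesis is a convergence of Bernstein functions, and gives the limit $\nu_0$ on $(0,\infty)$. Lemma 4(a) allows us to sum over backbones.

For $\phi\in C_c^\infty(0,\infty)$, set
$$Y(\phi)=\frac\tau2\sum_n\phi(n\tau/2)\operatorname{tr}(H/E)^n .$$
The sums in (3.1) and (3.2) factorize over linked components. By Lemma 4(b), the error (3.2) is negligible. So the joint moments of the $Y(\phi)$ converge to those prescribed by the stated cumulants.

For even $n$, convexity bounds $\operatorname{tr}(H/E)^n$ by its average over the even exponents in $[n/2,3n/2]$. The same estimates therefore bound all its moments, uniformly for $n\tau$ in a compact subset of $(0,\infty)$.

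An eigenvalue $\pm Ee^{\tau y/2}$ contributes to $Y(\phi)$ a Riemann sum of $t\mapsto\phi(t)e^{ty}$, with alternating signs if the eigenvalue is negative. This sum differs from the integral, or from zero in the alternating case, by at most $\tau$ times the total variation of that function. The error is thus at most $C\tau(e^{t'y}+e^{t''y})$, where $[t',t'']\subset(0,\infty)$ is a neighborhood of the support of $\phi$. Defining $Z_t$ from the values $y$ of the positive eigenvalues, we conclude that
$$Y(\phi)-\int\phi(t)Z_t\,dt\to0\quad\text{in every }L^p .$$
For bounded $y$ we have $y=(\mu-E)/\tau+o(1)$, so it suffices to study these values.

The moment bounds on $Z_t$ give tightness and uniform integrability. The points outside $[-R,R]$ contribute at most $e^{-Rt/2}(Z_{t/2}+Z_{3t/2})$ to $Z_t$. Hence every limit point has the stated cumulants, and these determine its moment measures.

It remains to see that the moment measures determine the law. Take $t=1/k$ and use $Z_t\le t^{-1}\int_{t/2}^{3t/2}Z_s\,ds$. We expand the $k$-th moment of the integral over set partitions of $\{1,\dots,k\}$. A block of size $n\ge2$ contributes at most $C^n$, by Lemma 4(a) with $T=2$. A singleton contributes at most $C+C\Phi(k)\le C\sqrt k$. There are at most $2^kk^{k-s}$ partitions with $s$ singletons, so
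$$\mathbb EZ_{1/k}^k\le(Ck^2)^k .$$
For continuous $g\ge0$ with compact support, $\sum g(y_i)\le C_gZ_{1/k}$ for all $k$. Carleman's criterion on the half-line then shows that the law of $\sum g(y_i)$ is determined by its moments. These laws determine the point process. ∎

## 4. The Tracy–Widom law for wide bands

We now assume $W\gg N^{5/6}$, and choose
$$\tau=\frac{B^{1/3}}A,\qquad A=\sum_xm^*_xf_x,\qquad B=\sum_xf_x^3 .$$
By Lemma 2, $A\sim N^{1/2}\int\varphi$ and $B\sim N^{-1/2}\int\varphi^3$. Therefore
$$\tau\sim\gamma N^{-2/3},\qquad\gamma=\frac{\big(\int_0^1\varphi^3\big)^{1/3}}{\int_0^1\varphi},\tag{4.1}$$
and $\gamma>1$ by Hölder's inequality. The assumption on $W$ says precisely that $\sqrt\tau\ll L^{-2}$. By Lemma 3, $h=O(\sqrt\tau)$ is then small compared with the spectral gap of $F$.

Equation (2.8) gives $\|(1-F)h\|=O(\tau\sqrt N)$. The part of $h$ orthogonal to $f$ thus has norm $O(L^2\tau\sqrt N)=o(\sqrt{\tau N})$. Since $f=O(N^{-1/2})$, the second identity in (2.8) becomes $B\langle f,h\rangle^2\sim\eta A$. For $z=z_a$ we obtain
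$$\big\|h^a-\sqrt{\lambda_a\tau A/B}\;f\big\|=o(\sqrt{\tau N}).\tag{4.2}$$
Taking the scalar product with $\tau m^*$ gives
$$\Phi(\lambda)=\sqrt\lambda .\tag{4.3}$$

Next, $F^{ab}=DFD$ with $D=1-\frac12(h^a+h^b)+O(\tau)$. This is a perturbation of $F$ of norm $O(\sqrt\tau)$. Its top eigenvector is $f+o(1)$ in norm, and its other eigenvalues stay below $1-cL^{-2}$. By (4.2), its top eigenvalue is
$$1-\sum_xf_x^2(h^a_x+h^b_x)+O(\tau L^2)=1-(1+o(1))\Delta,\qquad\Delta=\sqrt{AB\tau}\,\big(\sqrt{\lambda_a}+\sqrt{\lambda_b}\big).$$
Hence $\Delta\,(1-F^{ab})^{-1}=ff^{T}+o(1)$ in operator norm.

To estimate the entries of the propagator, write
$$K^{ab}=\sum_{j=1}^{2J-1}(F^{ab})^j+(F^{ab})^J(1-F^{ab})^{-1}(F^{ab})^J .$$
By (2.4), the first sum has entries $O(L^2/N)=o(1/(N\Delta))$, and the rows of $(F^{ab})^J$ have norm $O(N^{-1/2})$. Moreover $(F^{ab})^Jf=(1+O(J\sqrt\tau))f$ entrywise. Therefore, uniformly in $x$ and $y$,
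$$K^{ab}_{xy}=\frac{f_xf_y+o(1/N)}{\sqrt{AB\tau}\,(\sqrt{\lambda_a}+\sqrt{\lambda_b})} .$$

The sum over labels in (3.3) now factorizes. For a generic backbone, each root gives $A(1+o(1))$ and each trivalent vertex gives $B$. Our choice of $\tau$ ensures that
$$A^kB^{2r+k}(AB\tau)^{-(3r+2k)/2}=\tau^{-k},$$
so that
$$\mathcal A^\infty_{\mathfrak b}=\prod_e\frac1{\sqrt{\lambda_a}+\sqrt{\lambda_b}} .\tag{4.4}$$

For the GOE and GUE, we have $m=m_{\rm sc}$ and $K^{ab}_{xy}=N^{-1}m^am^b/(1-m^am^b)$. With $\tau=N^{-2/3}$, these give the same limits (4.3) and (4.4). By Proposition 5, the band matrix has the same limiting process as these ensembles. Since the Airy process has infinitely many points, the top points converge jointly. We have proved our main result.

**Theorem 6.** *Let $H$ be the non-periodic band matrix (1.1), with $N^{5/6}\ll W\ll N$. For every fixed $n$, the vector*
$$\Big(\frac{N^{2/3}}\gamma\,(\mu_i-E)\Big)_{1\le i\le n}$$
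*converges in law to the $n$ top points of the Airy$_\beta$ process. In particular, $\mu_1$ has Tracy–Widom fluctuations. The edge $E$ is the least $z$ for which (2.1) has a positive solution, and satisfies (2.7). The constant $\gamma>1$ is given by (4.1).*

As a check of the normalization, take $\beta=2$ and $k=1$. There is one generic backbone of genus one, and it has five edges. Inverting (4.3) and (4.4) gives the terms $t^{-3/2}/(2\sqrt\pi)$ and $t^{3/2}/(24\sqrt\pi)$. These agree with the known formula $\mathbb EZ_t=e^{t^3/12}/(2\sqrt\pi\,t^{3/2})$ for the Airy$_2$ process [11].

## 5. The edge process at the critical bandwidth

Suppose now that $W/N^{5/6}\to\alpha\in(0,\infty)$. We take
$$\tau=(6L^2)^{-2},\qquad\hbar=\lim\frac{(6L^2)^3}N=\frac{216}{\alpha^6}.$$
By Lemma 3, $h=O(L^{-2})$ at $z=Ee^{\lambda\tau/2}$. As in Lemma 2, the functions $6L^2(1-m_x(z))$ have locally uniform subsequential limits $u_\lambda$, with
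$$u_\lambda''=u_\lambda^2+\Lambda-\lambda,\qquad u_\lambda-u\ \text{ non-negative and bounded}.\tag{5.1}$$

Given two such functions, with positive parameters $\lambda_a$ and $\lambda_b$, consider the operator
$$-\partial_X^2+u_{\lambda_a}+u_{\lambda_b}.\tag{5.2}$$
A bounded function $d$ in its kernel vanishes to order four at the endpoints. Integrating by parts gives
$$\int\varphi^2\big((d/\varphi)'\big)^2+\int(u_{\lambda_a}+u_{\lambda_b}-2u)\,d^2=0,$$
so $d=0$. Applied to the difference of two solutions of (5.1), this shows that $u_\lambda$ is unique. By bounded convergence,
$$\Phi(\lambda)=\frac1\hbar\int_0^1(u_\lambda-u)\,dX.\tag{5.3}$$

Let $G_{ab}$ be the Green function of (5.2) vanishing at the endpoints. We claim that, as $x/N\to X$ and $y/N\to X'$ in $(0,1)$,
$$\frac N{6L^2}K^{ab}_{xy}\to G_{ab}(X,X').\tag{5.4}$$
Indeed, $(F^{ab})^j_{xy}$ equals $P^j_{xy}$ times the mean of the product of $m^am^b$ along a random walk bridge. Here the two ends carry square roots, and $m=0$ outside $I$. Let $j=\lceil6L^2s\rceil$. By the local limit theorem and the invariance principle, $NP^j_{xy}$ tends to the heat kernel of $\partial_X^2$ at time $s$, and the rescaled bridge tends to a Brownian bridge.

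The product is at most $Ce^{Cs}$. It converges to $\exp(-\int(u_{\lambda_a}+u_{\lambda_b}))$ along paths that stay in $(0,1)$, and to $0$ along paths that leave $[0,1]$. The Brownian bridge almost surely does one or the other. By the Feynman–Kac formula, $N(F^{ab})^j_{xy}$ thus tends to the heat kernel of (5.2). By (2.4) and the bound $\|F^{ab}\|\le1-cL^{-2}$ from Lemma 3, it is at most $Cs^{-1/2}e^{-cs}$. Integrating over $s$ proves (5.4), with a uniform bound on the left side.

A generic backbone has $2r+2k$ vertices and $3r+2k$ edges. Inserting (5.4) into (3.3), we find
$$\mathcal A^\infty_{\mathfrak b}=\hbar^{\,r}\int_{(0,1)^{2r+2k}}\prod_eG_{ab}(X_{e^-},X_{e^+})\,dX .\tag{5.5}$$

We still need the behavior of $\Phi$ at infinity. For $\lambda>\Lambda$, put $\zeta=\sqrt{\lambda-\Lambda}$. The bound $m\le m_{\rm sc}$ shows that $U=u_\lambda-\zeta$ is non-negative, and it solves $U''=U^2+2\zeta U$. The same equation has the one-wall solution [16]
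$$U_0(X)=\frac{3\zeta}{\sinh^2\big(X\sqrt{\zeta/2}\big)},$$
and $U-U_0\to0$ as $X\to0$. The function $U\mapsto U^2+2\zeta U$ is increasing and superadditive on $[0,\infty)$. The maximum principle therefore gives
$$U_0(X)\le U(X)\le U_0(X)+U_0(1-X).$$
Since $\int_0^{1/2}(U_0-6X^{-2})\,dX=-6\sqrt{\zeta/2}+O(1)$, we obtain
$$\hbar\,\Phi(\lambda)=\sqrt\lambda-6\sqrt2\,\lambda^{1/4}+O(1).\tag{5.6}$$
All hypotheses of Proposition 5 are now verified.

The second term of (5.6) comes from the walls, and it distinguishes the limit from the Airy process. By Lemma 4(a), the backbones with one face and $r\ge0$ have finite total mass near $t=0$. Hence, as $\lambda\to\infty$,
$$\int_0^1(1-e^{-\lambda t})\,\mathbb EZ_t\,dt=\Phi(\lambda)+O(1).$$
For the Airy process, the same lemma and (4.3) show that $\mathbb EZ_t$ is a multiple of $t^{-3/2}$ plus a function integrable at $0$. This remains true after an increasing affine change of the points. The integral above is then a multiple of $\sqrt\lambda$ plus $O(1)$, which is incompatible with (5.6). This proves our second result.

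**Theorem 7.** *Let $H$ be as in (1.1), with $W/N^{5/6}\to\alpha\in(0,\infty)$. The points $36L^4(\mu_i-E)$ converge in law to a point process that depends only on $\alpha$ and $\beta$. It is characterized by (5.3) and (5.5) through Proposition 5, and it is not an affine image of the Airy$_\beta$ process.*

## 6. Conclusion

Non-periodic band matrices have Airy statistics at the edge under the same condition $W\gg N^{5/6}$ as periodic ones, and this condition cannot be weakened to $W\ge\alpha N^{5/6}$ for any $\alpha$. The location and the scale of the edge, however, depend on the boundary. They are set by the extremal solution of (2.5) and by its zero mode $\varphi$. Theorem 6 uses the exact edge $E$, since the error in (2.7) may exceed $N^{-2/3}$.

We have not treated $W\ll N^{5/6}$, where we expect the boundary to be irrelevant for the largest eigenvalue, nor entries with asymmetric laws. Another natural problem is that of a bounded domain in higher dimension. There, equation (2.5) should become $\Delta u=u^2+\Lambda$ with blow-up on the boundary. The monotonicity used in Section 2 and the boundedness of the Green function are then lost, and new estimates would be needed.
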